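\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}

\title{Coarse separation and embeddings of nilpotent groups in symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the largest dimension of a simply connected nilpotent Lie group that coarsely embeds into a symmetric space $X$ of non-compact type is $\dim X-\rk X$. In particular, $\R^3$ does not coarsely embed into $\Hy^2\times\Hy^2$, which settles an open question recorded by Bensaid, Genevois and Tessera. More generally, a uniformly contractible manifold that coarsely embeds into $X$ with codimension $c<\rk X$ has growth at least $\exp(at^{1/(c+1)})$, and this exponent is optimal for $c=\rk X-1$. These statements also hold for regular maps.
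\end{abstract}

\tableofcontents

\section{Introduction}

The rank of a symmetric space $X$ of non-compact type is the largest dimension of a Euclidean space that embeds into it quasi-isometrically. Coarse embeddings are more flexible. Bensaid \cite{Ben22} proved that they cannot decrease the rank when the domain has no Euclidean factor, but a horosphere is a coarsely embedded copy of $\R^{n-1}$ in the hyperbolic space $\Hy^n$. More generally, the nilpotent factor of the Iwasawa decomposition coarsely embeds into $X$, and its dimension is $\dim X-\rk X$. In the other direction, no nilpotent group of dimension $\geq\dim X$ coarsely embeds into $X$ (see for instance \cite{KP20}). The two bounds meet in rank one. In higher rank they leave a gap, whose first instance is stated as an open question in the introduction of \cite{BGT24}: does $\R^3$ coarsely embed into $\Hy^2\times\Hy^2$?

\medskip\noindent
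Two restrictions on such an embedding were known. It cannot be quasi-isometric on any plane \cite[Theorem~1.6]{Ben22}. And it must be exponentially distorted, because its image coarsely separates $\Hy^2\times\Hy^2$, which no subset of subexponential growth does \cite[Theorem~1.19]{BGT24}. The second argument measures growth in the ambient metric. It cannot exclude the embedding, since horospheres are intrinsically flat and yet grow exponentially in $\Hy^n$.

\medskip\noindent
We close the gap for all symmetric spaces. Regular maps, which include coarse embeddings, are defined in \S\ref{sec:prelim}.

\begin{thm}\label{thm:Main}
Let $X$ be a symmetric space of non-compact type and let $d\geq0$. The largest dimension of a simply connected nilpotent Lie group that coarsely embeds into $X\times\R^d$ is
$$\dim X-\rk X+d.$$
The same is true with regular maps in place of coarse embeddings.
\end{thm}

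\noindent
By Malcev's theorem, the same number bounds the Hirsch length of a finitely generated nilpotent group with a regular map to $X\times\R^d$. For products of real hyperbolic spaces, the bound is attained by a product of horospheres, hence:

\begin{cor}\label{cor:Euclid}
The space $\R^k$ coarsely embeds into $\Hy^{n_1}\times\cdots\times\Hy^{n_q}\times\R^d$ if and only if $k\leq d+\sum_i(n_i-1)$. In particular, $\R^3$ does not coarsely embed into $\Hy^2\times\Hy^2$.
\end{cor}

\noindent
Theorem~\ref{thm:Main} follows from a statement in which the domain is not assumed to be homogeneous. Below, $\beta_Z$ is the growth function of $Z$ for its own metric, and a manifold is \emph{admissible} if it is complete, uniformly contractible, and has a finite growth function.

\begin{thm}\label{thm:Growth}
Let $X$ be a symmetric space of non-compact type, let $Y$ and $Z$ be admissible manifolds, and set $c:=\dim(X\times Y)-\dim Z$. Assume that $c<\rk X$ and that there is a regular map $Z\to X\times Y$. Then $c\geq0$ and, for some $a>0$ and all large $t$,
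$$\beta_Z(t)\geq\exp\big(a\,t^{1/(c+1)}\big).$$
\end{thm}

\noindent
One might expect exponential growth here, but the exponent cannot be improved when $c=\rk X-1$ (Proposition~\ref{prop:Sharp}).

\medskip\noindent
Our starting point is an idea of Bensaid, Genevois and Tessera \cite[\S3]{BGT26}. A set of subexponential growth cannot block all the rays of a binary tree. So, if it separates a space containing enough trees, then it separates directions at infinity, and this can be ruled out when those directions are well connected. We replace rays with Weyl sectors and use the connectivity of the Tits building. The proof has three parts.

\medskip\noindent
{\bf Ingredient 1: Random Weyl sectors.} Because of distortion, a random sector need not avoid the image of $Z$. We show instead that it is unlikely to pass near two points that are far apart in the sector and related by a short path in $Z$ (Theorem~\ref{thm:Sectors}). This estimate only involves the intrinsic growth of $Z$. A sector has polynomial growth, so any path of $Z$ that follows a bounded part of it can be shortened to polynomial length. As a result, $Z$ typically meets the sector in small pieces.

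\medskip\noindent
{\bf Ingredient 2: Pushing skeleta towards infinity.} The Tits building is $(\rk X-2)$-connected. So a complex of dimension $c<\rk X$ in $X\times Y$ can be pushed outwards in such a way that each simplex sweeps out boundedly many random sectors. The Lov\'asz local lemma makes all these sectors typical at once. We obtain a homotopy with bounded tracks that no path in $Z$ can follow from time $t$ to time $2t$ (Theorem~\ref{thm:Push}).

\medskip\noindent
{\bf Ingredient 3: Linking.} A regular map of codimension $c$ between admissible manifolds has an essential intersection with some $c$-dimensional complex, and this intersection persists under bounded homotopies (Proposition~\ref{prop:Linking}). This is a variant for regular maps of the coarse Alexander duality of Kapovich and Kleiner \cite{KK05}.

\medskip\noindent
{\bf Recipe.} Suppose that $Z$ grows slowly, and apply the homotopy of the second ingredient to the complex of the third. The intersection with $Z$ must persist from time $t$ to time $2t$, which the homotopy forbids.

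\paragraph{Discussion.} Two further ideas are borrowed. Leuzinger and Young \cite{LY21} used random flats to fill cycles below the rank while avoiding the cusps of an arithmetic group. Coning off from a random chamber is the proof of the Solomon--Tits theorem, in the randomised form used by Gromov \cite{Gro10}.

\medskip\noindent
The method also gives an intrinsic counterpart of the separation theorem of \cite{BGT24}. In rank at least two, a coarsely embedded graph of growth $\exp(o(\sqrt t))$ never coarsely separates, however distorted it is (Corollary~\ref{cor:Sep}). Horospheres show that this fails in rank one.

\medskip\noindent
We leave two questions open. The nilpotent group that attains the bound of Theorem~\ref{thm:Main} is usually not abelian, so we ask:

\begin{question}
What is the largest $k$ such that $\R^k$ coarsely embeds into $\mathrm{SL}_n(\R)/\mathrm{SO}(n)$?
\end{question}

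\begin{question}
What is the optimal exponent in Theorem~\ref{thm:Growth} when $0<c<\rk X-1$?
\end{question}

\section{Preliminaries}\label{sec:prelim}

Balls are closed, homology has integer coefficients, and $A^{+R}$ is the set of points at distance $\leq R$ from $A$. A set is \emph{$1$-separated} if its points are at pairwise distances $\geq1$, and a \emph{net} is a maximal $1$-separated set. The \emph{growth function} $\beta_Z(t)$ of a metric space $Z$ is the supremum of the cardinalities of the $1$-separated subsets of its balls of radius $t$.

\begin{definition}
A map $f:Z\to E$ is \emph{coarsely Lipschitz} if there is $\lambda$ such that $d(f(z),f(z'))\leq\lambda d(z,z')+\lambda$ for all $z,z'$. Such a map is
\begin{itemize}
\item a \emph{coarse embedding} if, for every $R$, the preimages of the balls of radius $R$ have uniformly bounded diameters;
\item \emph{regular} if, for every $R$, these preimages can be covered by a uniformly bounded number of unit balls.
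\end{itemize}
\end{definition}

\noindent
Regular maps were introduced for graphs in \cite{BST12}. They are stable under composition and under bounded perturbation. If $\beta_Z$ is finite, every coarse embedding of $Z$ is regular.

\begin{definition}
A complete Riemannian manifold $Z$ without boundary is \emph{admissible} if $\beta_Z(t)<\infty$ for all $t$ and if $Z$ is \emph{uniformly contractible}: for every $R$, there is $R'$ such that each ball of radius $R$ is null-homotopic in the concentric ball of radius $R'$.
\end{definition}

\noindent
Examples include a point, symmetric spaces of non-compact type, simply connected nilpotent Lie groups, universal covers of closed aspherical manifolds, and products of these. An admissible manifold is contractible, hence orientable. The next lemma is standard.

\begin{lemma}\label{lem:Nerve}
Let $E$ be an admissible manifold. There exist a simplicial complex $P$ of bounded degree, a continuous map $\iota:P\to E$ and a constant $D_0$ such that:
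\begin{itemize}
\item[(i)] $\iota(\sigma)$ has diameter $\leq D_0$ for every simplex $\sigma$;
\item[(ii)] for all $A\subset E$ and $R\geq0$, every class in the image of
$$H_j(E,E\setminus A^{+(R+2D_0)})\to H_j(E,E\setminus A^{+R})$$
is represented by $\iota_*b$, for a finite simplicial chain $b$ such that $\iota$ sends the simplices of $\partial b$ outside $A^{+R}$.
\end{itemize}
Moreover, a coarsely Lipschitz map from a Riemannian manifold to $E$ is at bounded distance from a continuous map.
\end{lemma}

\begin{proof}
Let $P$ be the nerve of the cover of $E$ by the open unit balls centred on a net, and let $p:E\to P$ be given by a partition of unity. Send each vertex of $P$ to the corresponding centre and extend over successive skeleta by uniform contractibility. This gives $\iota$, satisfying (i). Now triangulate $E$ with simplices of diameter $\leq1$. The same induction gives a homotopy from $\iota\circ p$ to the identity whose tracks have bounded diameter, say $\leq D_0$. It also proves the last assertion.

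Let $P_0$ be the subcomplex of simplices that $\iota$ sends outside $A^{+R}$. Then $p$ maps $E\setminus A^{+(R+2D_0)}$ into $P_0$, and the homotopy keeps this set outside $A^{+R}$. So the map in (ii) factors through $H_j(P,P_0)$.
\end{proof}

\paragraph{Symmetric spaces.} From now on, $X=G/K$ is a symmetric space of non-compact type and of rank $r$. Here $G$ is the identity component of its isometry group and $K$ is the stabiliser of a point $o$. We refer to \cite{Ebe96,BH99} for the following facts.

Let $\theta$ be the Cartan involution, $\fa$ a Cartan subspace, $\fa^+$ a closed Weyl chamber and $\Phi^+$ the set of positive roots. Write $m_\alpha:=\dim\mathfrak g_\alpha$. As $X$ has no Euclidean factor, $\Phi^+$ spans $\fa^*$. The Tits boundary of $X$ is a spherical building $\Delta$ of dimension $r-1$. It is CAT(1), and the stabiliser of any $x\in X$ acts transitively on its chambers. Let $\nu_x$ be the probability measure on the set of chambers that is invariant under this stabiliser.

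Let $C_0$ be the chamber defined by $\fa^+$. Given $x\in X$ and a chamber $C$, choose $g\in G$ with $go=x$ and $gC_0=C$. The \emph{Weyl sector}
$$V_{x,C}:\fa^+\to X,\qquad H\mapsto ge^Ho$$
is an isometric embedding, independent of the choice of $g$. We will use three properties.
\begin{itemize}
\item[(S1)] $d(V_{x,C}(H),V_{x',C}(H))\leq d(x,x')$, by convexity of the distance between asymptotic rays.
\item[(S2)] For every $D$, there is $A$ such that $\nu_x\leq A\nu_{x'}$ whenever $d(x,x')\leq D$.
\item[(S3)] Given a chamber $C'$, $\nu_x$-almost every chamber is opposite to $C'$. Two opposite chambers lie in a unique apartment.
\end{itemize}

\section{Random Weyl sectors}

Our goal here is the following pair of estimates. The first is an analogue for sectors of the ray-avoidance lemma of \cite[\S3]{BGT26}. The second deals with distortion: it puts no bound on the growth of the family $(x_i)$.

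\begin{thm}\label{thm:Sectors}
For all $R,N\geq1$, there exist $A,a>0$ such that the following holds. Let $x\in X$, $T\geq1$ and $b\geq0$, and let $C$ be a random chamber of law $\nu_x$.
\begin{itemize}
\item[(i)] Let $J\subset X$ be finite. The probability that $V_{x,C}(H)\in J^{+R}$ for some $H\in\fa^+$ with $b\leq\|H\|\leq T$ is at most $AT^r|J|e^{-ab}$.
\item[(ii)] Let $(x_i)_{i\in I}$ be a family in $X$ with at most $N$ members in each ball of radius $R+2$. Let $\sim$ be a symmetric relation on $I$ such that each index is related to at most $m$ indices. The probability that there exist $i\sim j$ and $H,H'\in\fa^+$ of norms $\leq T$ with
$$d(x_i,V_{x,C}(H))\leq R,\qquad d(x_j,V_{x,C}(H'))\leq R,\qquad\|H-H'\|\geq b$$
is at most $AT^{2r}me^{-ab}$.
\end{itemize}
\end{thm}

\subsection{Shadows}

Let $\mu$ be the Haar probability measure of $K$. For $H\in\fa^+$, set
$$K_R(H):=\{k\in K\mid d(ke^Ho,e^Ho)\leq R\}.$$
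The next statement is a two-point version of the classical shadow estimate.

\begin{lemma}\label{lem:Shadow}
For every $R\geq1$, there is $A$ such that, for all $H,H'\in\fa^+$,
\begin{align*}
\mu(K_1(H))&\geq A^{-1}\exp\Big(-\sum_{\alpha\in\Phi^+}m_\alpha\,\alpha(H)\Big),\\
\mu(K_R(H)\cap K_R(H'))&\leq A\exp\Big(-\sum_{\alpha\in\Phi^+}m_\alpha\max(\alpha(H),\alpha(H'))\Big).
\end{align*}
\end{lemma}

\begin{proof}
Endow $\mathfrak g$ with a $\theta$-invariant Euclidean norm for which the root space decomposition is orthogonal. Each $U\in\mathfrak k$ is uniquely a sum $U_0+\sum_{\alpha\in\Phi^+}(U_\alpha+\theta U_\alpha)$, where $U_\alpha\in\mathfrak g_\alpha$ and $U_0\in\mathfrak k$ centralises $\fa$. We have
$$\Ad(e^{-H})U=U_0+\sum_{\alpha\in\Phi^+}\big(e^{-\alpha(H)}U_\alpha+e^{\alpha(H)}\theta U_\alpha\big).$$
So $\|\Ad(e^{-H})U\|$ is comparable, uniformly in $H\in\fa^+$, to the largest of the numbers $\|U_0\|$ and $e^{\alpha(H)}\|U_\alpha\|$. Fix a small $\varepsilon>0$ and set
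$$Q(H):=\{U\in\mathfrak k\mid\|U\|\leq\varepsilon,\ \|\Ad(e^{-H})U\|\leq\varepsilon\}.$$
The measures of $\exp Q(H)$ and of $\exp(Q(H)\cap Q(H'))$ are then comparable to the two exponentials in the statement. For small $\varepsilon$ we have $\exp Q(H)\subset K_1(H)$, which proves the lower bound.

For the upper bound, let $\mathcal U:=\exp\{U\in\mathfrak g\mid\|U\|\leq\varepsilon\}$. Recall that a matrix has at most one logarithm with spectrum in the strip $\{|\mathrm{Im}\,\zeta|<\pi\}$. We take $\varepsilon$ so small that $\ad U$ has its spectrum in this strip whenever $\|U\|\leq\varepsilon$, and that $K\cap\mathcal U=\exp\{U\in\mathfrak k\mid\|U\|\leq\varepsilon\}$. Suppose that $k=\exp U\in K\cap\mathcal U$ and that $e^{-H}ke^H=\exp U'\in\mathcal U$, where $U,U'$ have norms $\leq\varepsilon$. The operator $\ad(\Ad(e^{-H})U)$ has the same spectrum as $\ad U$ and the same exponential as $\ad U'$. Hence $\Ad(e^{-H})U=U'$, and so $U\in Q(H)$.

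Partition the compact set $\{g\in G\mid d(go,o)\leq R\}$ into finitely many pieces $\Omega$ satisfying $\Omega^{-1}\Omega\subset\mathcal U$. Sort the elements $k$ of $K_R(H)\cap K_R(H')$ according to the pieces that contain $k$, $e^{-H}ke^H$ and $e^{-H'}ke^{H'}$. The number of classes is bounded independently of $H$ and $H'$. By the previous paragraph, each class lies in a left translate of $\exp(Q(H)\cap Q(H'))$.
\end{proof}

\subsection{Pairs of points near a sector}

\begin{proof}[Proof of Theorem~\ref{thm:Sectors}]
We may assume that $x=o$ and $C=kC_0$, where $k$ has law $\mu$. A net of $\{H\in\fa^+\mid\|H\|\leq T\}$ has $O(T^r)$ elements. So it suffices to bound the probabilities for fixed $H$ and $H'$, with $R+1$ and $b-2$ in place of $R$ and $b$. Set
$$O(y,H):=\{k\in K\mid d(ke^Ho,y)\leq R+1\}.$$
If $k_0\in O(y,H)$, then $O(y,H)\subset k_0K_{2R+2}(H)$. Since the roots span $\fa^*$, there is $a>0$ such that
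\begin{equation}\label{eq:roots}
\sum_{\alpha\in\Phi^+}m_\alpha|\alpha(H)|\geq2a\|H\|\quad\text{for all }H\in\fa.
\end{equation}
Thus (i) follows from Lemma~\ref{lem:Shadow} with $H'=H$.

For (ii), we first count the indices $i$ such that $O(x_i,H)\neq\emptyset$. For such an index, the set $\{k\mid d(ke^Ho,x_i)\leq R+2\}$ contains a left translate of $K_1(H)$. Each $k$ lies in at most $N$ of these sets. So there are at most $N/\mu(K_1(H))$ such indices.

Each of them is related to at most $m$ indices $j$, and $O(x_i,H)\cap O(x_j,H')$ lies in a left translate of $K_{2R+2}(H)\cap K_{2R+2}(H')$. By Lemma~\ref{lem:Shadow}, the probability to be estimated is at most a constant times
$$m\exp\Big(-\sum_{\alpha\in\Phi^+}m_\alpha\max(0,\alpha(H'-H))\Big).$$
As $\sim$ is symmetric, the same bound holds with $H$ and $H'$ exchanged. The two sums in the exponents add up to $\sum m_\alpha|\alpha(H-H')|$. By \eqref{eq:roots}, one of them is at least $a\|H-H'\|$.
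\end{proof}

\section{Pushing skeleta towards infinity}\label{sec:Push}

Throughout this section, $Y$ is an admissible manifold and $E:=X\times Y$. We fix $P,\iota,D_0$ as in Lemma~\ref{lem:Nerve} and an integer $0\leq c<r$. The \emph{carrier} of a point of $P$ is the smallest simplex containing it.

\begin{definition}
Let $L\subset P$ be a subcomplex, and let $f:Z\to E$ and $F:L\times[0,2t]\to E$ be two maps. A \emph{$(D,\ell)$-crossing} is a finite sequence $(u_i,s_i,z_i)_{0\leq i\leq q}$ in $L\times[t,2t]\times Z$ such that:
\begin{itemize}
\item $s_0=t$ and $s_q=2t$;
\item $d(F(u_i,s_i),f(z_i))\leq D$ for every $i$;
\item for $i<q$, the carriers of $u_i$ and $u_{i+1}$ meet, $|s_i-s_{i+1}|\leq1$, and $d(z_i,z_{i+1})\leq\ell$.
\end{itemize}
\end{definition}

\begin{thm}\label{thm:Push}
Let $f:Z\to E$ be a regular map from a metric space satisfying
\begin{equation}\label{eq:slow}
\liminf_{t\to\infty}\ t^{-1/(c+1)}\log\beta_Z(t)=0.
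\end{equation}
For all $D,\ell\geq0$, there is $t\geq1$ with the following property. For every finite subcomplex $L\subset P$ of dimension $\leq c$, there is a continuous map $F:L\times[0,2t]\to E$ that satisfies $d(F(u,s),\iota(u))\leq s$ for all $(u,s)$ and has no $(D,\ell)$-crossing.
\end{thm}

\noindent
It is essential that $t$ does not depend on $L$. In Section~\ref{sec:Tits} we construct a random map $F$, and in Section~\ref{sec:NoCross} we show that it has no crossing with positive probability.

\subsection{Random maps to the Tits building}\label{sec:Tits}

Fix $L$ as in the theorem. For each simplex $\sigma$ of $L$, let $(x_\sigma,y_\sigma)\in X\times Y$ be the image under $\iota$ of one of its vertices. Let $C_\sigma$ be a random chamber of law $\nu_{x_\sigma}$, all these chambers being independent.

We define a finite indexed family $\mathcal C_\sigma$ of random chambers by induction on $\dim\sigma$. If $\sigma$ is a vertex, it consists of $C_\sigma$ alone. Otherwise, consider a facet $\tau$ of $\sigma$ and a member $C'$ of $\mathcal C_\tau$. The chambers $C'$ and $C_\sigma$ are independent, so they are almost surely opposite by (S3). We put in $\mathcal C_\sigma$ all the chambers of the apartment they span, indexed by their Weyl distances from $C_\sigma$, and we do so for every pair $(\tau,C')$. Let $\Delta_\sigma\subset\Delta$ be the union of the closed chambers in $\mathcal C_\sigma$. Note that $\Delta_\tau\subset\Delta_\sigma$ whenever $\tau\subset\sigma$.

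\begin{lemma}\label{lem:Law}
There is a constant $A_0$, independent of $L$, such that $\mathcal C_\sigma$ has at most $A_0$ members, each of which has law $\leq A_0\nu_{x_\sigma}$. The family $\mathcal C_\sigma$ depends only on the variables $C_\tau$ with $\tau\subset\sigma$.
\end{lemma}

\begin{proof}
Only the bound on the law needs an argument. Each member of $\mathcal C_\sigma$ is a $G$-equivariant function of $(C_\tau)_{\tau\subset\sigma}$, defined almost everywhere. If all these variables had law $\nu_{x_\sigma}$, the law of this member would be invariant under the stabiliser of $x_\sigma$, hence equal to $\nu_{x_\sigma}$. By (S2), their actual joint law is at most a constant times this product measure.
\end{proof}

\begin{lemma}\label{lem:Tits}
Almost surely, there is a continuous map $\varphi:L\to\Delta$ sending each simplex $\sigma$ into the $(\dim\sigma)$-skeleton of $\Delta_\sigma$.
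\end{lemma}

\begin{proof}
Send each vertex $v$ to a vertex of $C_v$. Let $\sigma$ have dimension $j$, where $1\leq j\leq c\leq r-1$, and assume that $\varphi$ is defined on $\partial\sigma$. Then $\varphi(\partial\sigma)$ lies in the $(r-2)$-skeleton of $\Delta_\sigma$.

Fix a point $\xi$ in the interior of $C_\sigma$. The complex $\Delta_\sigma$ is a union of apartments containing $C_\sigma$. In each of them, the antipode of $\xi$ is interior to a chamber. So every point of $\varphi(\partial\sigma)$ is at distance $<\pi$ from $\xi$. The geodesic joining it to $\xi$ lies in $\Delta_\sigma$, and it varies continuously with the point since $\Delta$ is CAT(1). Coning along these geodesics extends $\varphi$ to a map $\sigma\to\Delta_\sigma$. Cellular approximation relative to $\partial\sigma$ moves this map into the $j$-skeleton.
\end{proof}

\noindent
For $u\in L$ with $\iota(u)=(x,y)$, define $F(u,s):=(x_s,y)$, where $x_s$ is the point at distance $s$ from $x$ on the ray from $x$ to $\varphi(u)$. The map $F$ is continuous, and $d(F(u,s),\iota(u))=s$.

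Let $\fa^+_c$ be the union of the faces of $\fa^+$ of dimension $\leq c+1$. By (S1), for all $u\in\sigma$ and $s\geq0$, there exist $C\in\mathcal C_\sigma$ and $H\in\fa^+_c$ such that
\begin{equation}\label{eq:near}
\|H\|=s\quad\text{and}\quad d\big(F(u,s),(V_{x_\sigma,C}(H),y_\sigma)\big)\leq D_0.
\end{equation}

\subsection{Ruling out crossings}\label{sec:NoCross}

\begin{proof}[Proof of Theorem~\ref{thm:Push}]
No constant below depends on $L$ or on $t\geq1$. Fix a net $Z_0\subset Z$. Since $f$ is coarsely Lipschitz, we may enlarge $D$ and $\ell$ and consider only crossings whose points $z_i$ belong to $Z_0$. Set $R:=D+D_0+1$.

A \emph{label} is a pair $(\sigma,C)$ with $C\in\mathcal C_\sigma$. It \emph{sees} $z\in Z_0$ \emph{at} $H\in\fa^+$ if
$$d\big(f(z),(V_{x_\sigma,C}(H),y_\sigma)\big)\leq R.$$
The set $\{H\in\fa^+_c\mid\|H\|\leq2t\}$ is covered by $O(t^{c+1})$ unit balls. Since $f$ is regular, a label sees at most $A_1t^{c+1}$ points at vectors of this set, for some constant $A_1$.

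Two simplices of $L$ are \emph{near} if some simplex of $L$ meets both. As $P$ has bounded degree, there is $N_1$ such that, for every $\sigma$, at most $N_1$ labels $(\tau,C)$ have $\tau$ near $\sigma$. Set
$$\Lambda:=(\ell+1)N_1A_1t^{c+1},$$
and say that $z,z'\in Z_0$ are \emph{related} if $d(z,z')\leq\Lambda$. Each point is related to at most $\beta_Z(\Lambda)$ points. We consider two kinds of bad events.
\begin{itemize}
\item The event $\mathcal A_\sigma$, for a simplex $\sigma$: some label $(\sigma,C)$ sees two related points at vectors $H,H'$ of norms $\leq2t$ with $\|H-H'\|\geq t/(2N_1)$.
\item The event $\mathcal B_{\sigma,\tau}$, for disjoint near simplices $\sigma,\tau$: there are related points $z,z'$ such that a label $(\sigma,C)$ sees $z$ at some $H\in\fa^+_c$ with $\|H\|\leq2t$, and a label $(\tau,C')$ sees $z'$ at some $H'$ with $t\leq\|H'\|\leq2t$.
\end{itemize}

\begin{claim}\label{claim:LLL}
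There are arbitrarily large values of $t$, independent of $L$, such that with positive probability no bad event occurs.
\end{claim}

\noindent
Write $f=(f_X,f_Y)$. To estimate the probability of $\mathcal A_\sigma$, consider the family of points $f_X(z)$, indexed by those $z\in Z_0$ with $d(f_Y(z),y_\sigma)\leq R$. By regularity, it has boundedly many members in each ball of radius $R+2$. So we can apply Theorem~\ref{thm:Sectors}(ii), together with Lemma~\ref{lem:Law}.

For $\mathcal B_{\sigma,\tau}$, note that $\mathcal C_\sigma$ and $\mathcal C_\tau$ are independent, because $\sigma$ and $\tau$ have no common face. Once $\mathcal C_\sigma$ is fixed, there are at most $A_0A_1t^{c+1}\beta_Z(\Lambda)$ candidates for $z'$. We apply Theorem~\ref{thm:Sectors}(i) to their images under $f_X$, again with Lemma~\ref{lem:Law}. As $c+1\leq r$, we find that every bad event has probability at most
$$p(t):=A_2t^{2r}\beta_Z(\Lambda)e^{-a_2t}$$
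for some constants $A_2,a_2>0$. Since $\Lambda$ is a constant multiple of $t^{c+1}$, assumption \eqref{eq:slow} gives $\liminf_{t\to\infty}p(t)=0$.

Each bad event is determined by boundedly many of the independent variables $C_\sigma$, and each variable is involved in boundedly many events. So each event shares variables with at most $\delta$ others, for a constant $\delta$. By the Lov\'asz local lemma \cite[Corollary~5.1.2]{AS08}, if $e(\delta+1)p(t)\leq1$, then all the bad events are avoided with positive probability. This proves the claim.

\medskip\noindent
Fix $t>2N_1$ as in the claim. Choose the chambers so that no bad event occurs and Lemma~\ref{lem:Tits} applies. Suppose that the resulting map $F$ has a crossing $(u_i,s_i,z_i)_{0\leq i\leq q}$, and let $\sigma_i$ be the carrier of $u_i$. By \eqref{eq:near}, some label $(\sigma_i,C_i)$ sees $z_i$ at a vector $H_i\in\fa^+_c$ of norm $s_i$.

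Let $j$ be the first index such that $\sigma_j\cap\sigma_0=\emptyset$, or $j:=q$ if there is none. The simplices $\sigma_0,\ldots,\sigma_j$ are all near $\sigma_0$. So at most $N_1$ labels occur up to the index $j$, and the sequence $z_0,\ldots,z_j$ takes at most $N_1A_1t^{c+1}$ values. Its steps have length $\leq\ell$. Erasing loops, we see that any two of the points $z_0,\ldots,z_j$ are related.

If $\sigma_j\cap\sigma_0=\emptyset$, then $z_0$ and $z_j$ show that $\mathcal B_{\sigma_0,\sigma_j}$ occurs, a contradiction. Otherwise $j=q$, and the numbers $s_0,\ldots,s_j$ go from $t$ to $2t$ in steps of size $\leq1$. No event $\mathcal A_\sigma$ occurs, and $|s_i-s_{i'}|\leq\|H_i-H_{i'}\|$. So the values $s_i$ attached to any one label lie in an interval of length $\leq t/(2N_1)$. It follows that
$$t\leq N_1\Big(\frac{t}{2N_1}+1\Big),$$
which contradicts $t>2N_1$.
\end{proof}

\section{Regular maps into symmetric spaces}

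We now turn to Theorems~\ref{thm:Main} and~\ref{thm:Growth}. The first two subsections are purely topological.

\subsection{Linking}

Let $Z$ and $E$ be admissible manifolds of dimensions $k$ and $n$, and let $f:Z\to E$ be a continuous regular map. Note that $f$ is proper. Let $\iota:P\to E$ be given by Lemma~\ref{lem:Nerve}, and set
$$\mathcal O:=\{(e,z)\in E\times Z\mid e\neq f(z)\}.$$
For a subcomplex $L\subset P$, set
$$U_R(L):=\{(u,z)\in L\times Z\mid d(\iota(u),f(z))>R\}.$$
We work in $E\times Z$ because different sheets of $f$ may cancel in $E$.

\begin{prop}\label{prop:Linking}
We have $n\geq k$. For every $R\geq0$, there is a finite subcomplex $L\subset P$ of dimension $\leq n-k$ such that the map
$$(\iota\times\mathrm{id})_*:H_n(L\times Z,U_R(L))\to H_n(E\times Z,\mathcal O)$$
is non-zero.
\end{prop}

\noindent
For a simplex $\sigma$ of $P$, consider the compact set $Z_\sigma^R:=f^{-1}(\iota(\sigma)^{+R})$. Regularity is used through the following observation.

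\begin{lemma}\label{lem:Fibres}
For every $R$, there is $R'\geq R$ such that the map
$$H_q(Z,Z\setminus Z_\sigma^{R'})\to H_q(Z,Z\setminus Z_\sigma^R)$$
is zero for every simplex $\sigma$ and every $q<k$.
\end{lemma}

\begin{proof}
The set $Z_\sigma^R$ is covered by $N$ unit balls, where $N$ does not depend on $\sigma$. Grouping the balls that meet, we write it as a finite disjoint union of compact sets of diameter $\leq2N$. Each of these is null-homotopic in a neighbourhood of uniformly bounded radius. As $f$ is coarsely Lipschitz, these neighbourhoods lie in $Z_\sigma^{R'}$ for some $R'$ independent of $\sigma$.

Thus the inclusion $Z_\sigma^R\hookrightarrow Z_\sigma^{R'}$ is homotopic to a locally constant map, so it induces zero on \v Cech cohomology in positive degrees. We conclude with the duality isomorphism $H_q(Z,Z\setminus A)\cong\check H^{k-q}(A)$, which is natural in the compact set $A$ \cite[\S VI.8]{Bre93}.
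\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Linking}]
Let $C_*(P)$ denote simplicial chains and $S_*$ singular chains. Consider the subgroup of $C_*(P)\otimes S_*(Z)$ spanned by the elements $\sigma\otimes s$, where $s$ is a singular simplex of $Z\setminus Z_\sigma^R$. It is a subcomplex, because $Z_\tau^R\subset Z_\sigma^R$ whenever $\tau\subset\sigma$. The quotient is the complex
$$\mathcal D_R=\bigoplus_\sigma\ \sigma\otimes S_*(Z,Z\setminus Z_\sigma^R).$$
The cross product gives chain maps
$$\mathcal D_R\to S_*(P\times Z,U_R(P))\to S_*(E\times Z,\mathcal O),$$
which are compatible with the projections $\mathcal D_{R'}\to\mathcal D_R$ for $R'\geq R$. Call an $n$-cycle of $\mathcal D_R$ \emph{essential} if its image in $H_n(E\times Z,\mathcal O)$ is non-zero.

First, every $\mathcal D_R$ contains an essential cycle. Fix $z_0\in Z$, and apply Lemma~\ref{lem:Nerve}(ii) to $A=\{f(z_0)\}$ and to the orientation class of $E$. We get an $n$-chain $b$ such that $\iota_*b$ generates $H_n(E,E\setminus\{f(z_0)\})$, and such that $z_0\notin Z_\tau^R$ for each simplex $\tau$ of $\partial b$. So $b\otimes z_0$ is a cycle of $\mathcal D_R$. The Thom class of the diagonal of $E\times E$ restricts to a generator on each slice $(E,E\setminus\{e\})\times\{e\}$ \cite[\S11]{MS74}. Its pull-back under $\mathrm{id}\times f$ belongs to $H^n(E\times Z,\mathcal O)$ and takes the value $\pm1$ on $\iota_*b\times z_0$. Hence $b\otimes z_0$ is essential.

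Next, let $R'$ be given by Lemma~\ref{lem:Fibres}. Let $\zeta$ be an essential cycle of $\mathcal D_{R'}$ that involves only simplices of $P$ of dimension $\leq j$, where $j>n-k$. Write its top part as the finite sum $\sum_{\dim\sigma=j}\sigma\otimes\zeta_\sigma$. Each $\zeta_\sigma$ is a cycle of $(Z,Z\setminus Z_\sigma^{R'})$ of degree $n-j<k$. So it is the boundary of a chain $\eta_\sigma$ of $(Z,Z\setminus Z_\sigma^R)$. Then
$$\zeta-(-1)^j\,\partial\Big(\sum_{\dim\sigma=j}\sigma\otimes\eta_\sigma\Big)$$
is an essential cycle of $\mathcal D_R$ that involves only simplices of dimension $\leq j-1$.

Starting from a sufficiently large radius and repeating this step at most $n+1$ times, we get an essential cycle of $\mathcal D_R$ that involves only simplices of dimension $\leq n-k$. It is non-zero, so $n\geq k$. We take for $L$ the union of these finitely many simplices.
\end{proof}

\subsection{Persistence of intersections}

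An \emph{$\eta$-chain} in a metric space is a finite sequence whose consecutive points are at distance $\leq\eta$.

\begin{lemma}\label{lem:Persist}
Let $M$ be a metric space, $U\subset M$ a subset, and $\Omega:=M\times[t,2t]$. Let $B\subset\Omega$ be a closed set disjoint from $U\times[t,2t]$. Assume that, for some $\eta>0$, no $\eta$-chain in $B$ joins $M\times\{t\}$ to $M\times\{2t\}$. Then the map
$$H_*(M,U)\to H_*(\Omega,\Omega\setminus B)$$
induced by the inclusion of any slice $M\times\{s\}$ is zero.
\end{lemma}

\begin{proof}
The inclusions of the slices are homotopic as maps of pairs. Let $B_0$ be the set of points of $B$ joined to $B\cap(M\times\{t\})$ by an $\eta$-chain in $B$, and let $B_1:=B\setminus B_0$. These sets are closed and disjoint. Their complements are open and cover $\Omega$, so the relative Mayer--Vietoris sequence shows that
$$H_*(\Omega,\Omega\setminus B)\to H_*(\Omega,\Omega\setminus B_0)\oplus H_*(\Omega,\Omega\setminus B_1)$$
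is injective. A class coming from $H_*(M,U)$ vanishes in the first summand because $B_0$ misses $M\times\{2t\}$. It vanishes in the second because $B_1$ misses $M\times\{t\}$.
\end{proof}

\noindent
We metrise a finite complex $L$ by the supremum norm on barycentric coordinates. If $\dim L\leq c$, two points at distance $<1/(c+1)$ have intersecting carriers, since every point has a coordinate $\geq1/(c+1)$.

\subsection{Proofs of Theorems~\ref{thm:Main} and~\ref{thm:Growth}}

\begin{proof}[Proof of Theorem~\ref{thm:Growth}]
Set $E:=X\times Y$ and $n:=\dim E$. By Lemma~\ref{lem:Nerve}, we may assume that the regular map $f:Z\to E$ is continuous. Proposition~\ref{prop:Linking} gives $c\geq0$. If the lower bound on $\beta_Z$ fails, then \eqref{eq:slow} holds. In this case, we choose successively:
\begin{itemize}
\item $t$, given by Theorem~\ref{thm:Push} for $D=0$ and $\ell=1$;
\item a finite complex $L$ of dimension $\leq c$, given by Proposition~\ref{prop:Linking} for $R=2t$;
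\item a map $F:L\times[0,2t]\to E$ without $(0,1)$-crossing, given by Theorem~\ref{thm:Push}.
\end{itemize}
Set $M:=L\times Z$ and $U:=U_{2t}(L)$. Consider the map
$$\Psi:M\times[0,2t]\to E\times Z,\qquad(u,z,s)\mapsto(F(u,s),z).$$
It coincides with $\iota\times\mathrm{id}$ at $s=0$. It sends $U\times[0,2t]$ into $\mathcal O$, because $d(F(u,s),\iota(u))\leq2t$. So the non-zero map of Proposition~\ref{prop:Linking} is also induced by $\Psi(\cdot,t)$. It therefore factors through $H_n(\Omega,\Omega\setminus B)$, where
$$\Omega:=M\times[t,2t]\quad\text{and}\quad B:=\{(u,z,s)\in\Omega\mid F(u,s)=f(z)\}.$$
For $\eta<1/(c+1)$, an $\eta$-chain in $B$ from $M\times\{t\}$ to $M\times\{2t\}$ would be a $(0,1)$-crossing. So there is no such chain, and our map is zero by Lemma~\ref{lem:Persist}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
A simply connected nilpotent Lie group $Z$, with a left-invariant metric, is admissible and has polynomial growth. If it has a regular map to $X\times\R^d$, Theorem~\ref{thm:Growth} forces $\dim X+d-\dim Z\geq r$.

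Conversely, let $N$ be the nilpotent factor of the Iwasawa decomposition of $G$. It has dimension $\dim X-r$ and acts properly by isometries on $X$. So an orbit map gives a coarse embedding $N\times\R^d\to X\times\R^d$.
\end{proof}

\noindent
Corollary~\ref{cor:Euclid} follows, since $N$ is abelian when $X$ is a product of real hyperbolic spaces.

\section{Other applications}

We end with a separation theorem, an example showing that our exponent is optimal, and a consequence for maps between symmetric spaces.

\subsection{Coarse separation by distorted subspaces}

For coarse embeddings, the domain need not be a manifold.

\begin{thm}\label{thm:Complement}
Let $Y$ be an admissible manifold, $E:=X\times Y$, and $0\leq c<r$. Let $f:Z\to E$ be a coarse embedding of a metric space satisfying \eqref{eq:slow}, and set $S:=f(Z)$. For every $D\geq0$, there is $R\geq D$ such that the map
$$H_c(E,E\setminus S^{+R})\to H_c(E,E\setminus S^{+D})$$
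is zero.
\end{thm}

\begin{proof}
Choose $\ell$ so that $d(f(z),f(z'))\leq2D+3$ implies $d(z,z')\leq\ell$. Let $t$ be given by Theorem~\ref{thm:Push} for $D+1$ and $\ell$, and set $R:=D+2t+2D_0$. By Lemma~\ref{lem:Nerve}(ii), every class in the image of our map comes from $H_c(L,L_0)$, where $L$ is a finite subcomplex of dimension $\leq c$ and $\iota(L_0)$ avoids $S^{+(D+2t)}$.

Let $F$ be the map given by Theorem~\ref{thm:Push} for $L$. It sends $L_0\times[0,2t]$ outside $S^{+D}$. So our class comes from $H_c(L,L_0)$ through $H_c(\Omega,\Omega\setminus B)$, where $\Omega:=L\times[t,2t]$ and $B:=\Omega\cap F^{-1}(S^{+D})$.

Choose $\eta<1/(c+1)$ so that $F$ sends $\eta$-close points to $1$-close points. Suppose that an $\eta$-chain $(u_i,s_i)$ in $B$ joins the two ends of $\Omega$. Choosing $z_i$ with $d(F(u_i,s_i),f(z_i))\leq D+1$, we obtain a $(D+1,\ell)$-crossing, which is impossible. Lemma~\ref{lem:Persist} now shows that our class is zero.
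\end{proof}

\noindent
For $c=1$, the theorem says that any two points at distance $>R$ from $S$ are joined by a path avoiding $S^{+D}$. This is the failure of coarse separation in the sense of \cite{BGT24}, hence:

\begin{cor}\label{cor:Sep}
Assume that $\rk X\geq2$, and let $Y$ be an admissible manifold. If a graph $Z$ satisfies $\log\beta_Z(t)=o(\sqrt t)$, then no coarsely embedded copy of $Z$ coarsely separates $X\times Y$. \qed
\end{cor}

\subsection{Manifolds of intermediate growth}

\begin{prop}\label{prop:Sharp}
Assume that $r\geq2$, and let $1/r<\alpha<1$. There is an admissible manifold $Z$ of dimension $\dim X-r+1$ that coarsely embeds into $X$ and satisfies $\log\beta_Z(t)=O(t^\alpha)$.
\end{prop}

\begin{proof}
Since $\alpha>1/r$, the snowflake $([0,1],|\cdot|^\alpha)$ has a bi-Lipschitz embedding into $\R^r$ \cite[\S4]{Ass83}. For $r=2$, this is a von Koch curve. Rescale around the midpoint, pass to a limit, and convolve with a bump function. We get a smooth Lipschitz curve $\omega:\R\to\fa$ and a constant $A$ such that
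$$A^{-1}|s-s'|^\alpha-A\leq\|\omega(s)-\omega(s')\|\leq A|s-s'|^\alpha+A.$$

In the coordinates $(n,H)\mapsto ne^Ho$, the metric of $X=N\times\fa$ is $g_H+dH^2$, where $g_H$ is a left-invariant metric on $N$. The spaces $(N,g_H)$ are pairwise isometric, by conjugation. There is $\kappa$ such that $g_H\leq e^{2\kappa\|H-H'\|}g_{H'}$ for all $H,H'$. Let $Z$ be $N\times\R$ with the metric $g_{\omega(s)}+ds^2$, and let $f(n,s):=(n,\omega(s))$.

The map $f$ is Lipschitz. If $f(n,s)$ and $f(n',s')$ are at distance $\leq R$, then $\|\omega(s)-\omega(s')\|\leq R$, which bounds $|s-s'|$. Moreover, $n$ and $n'$ are at distance $\leq Re^{\kappa R}$ for $g_{\omega(s)}$. So $f$ is a coarse embedding.

A ball of radius $t$ centred at $(n,s)$ lies in $N\times[s-t,s+t]$. On this set, the metric of $Z$ is $e^{\kappa A(t^\alpha+1)}$-bi-Lipschitz to the product metric $g_{\omega(s)}+ds^2$. Since $N$ is complete and uniformly contractible, so is $Z$. Since $N$ has polynomial growth, $\beta_Z(t)$ is bounded by a polynomial in $t$ and $e^{\kappa A(t^\alpha+1)}$.
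\end{proof}

\subsection{Corank}

The quantity $\dim X-\rk X$ is the \emph{corank} of $X$. It was introduced as an obstruction to quasi-isometric embeddings in the form of the subexponential corank of Buyalo and Schroeder \cite{BS02}. Related obstructions to regular maps are due to Hume, Mackay and Tessera \cite{HMT23}. Theorem~\ref{thm:Main} characterises the corank in terms of regular maps. Since these can be composed, we obtain:

\begin{cor}
Let $X$ and $X'$ be symmetric spaces of non-compact type. If there is a regular map $X'\times\R^{d'}\to X\times\R^d$, then
$$\dim X'-\rk X'+d'\leq\dim X-\rk X+d.$$
\end{cor}

\begin{thebibliography}{BGT26}
\footnotesize

\bibitem[AS08]{AS08} N.~Alon and J.~Spencer. \emph{The probabilistic method}, third edition. Wiley, 2008.

\bibitem[Ass83]{Ass83} P.~Assouad. Plongements lipschitziens dans $\R^n$. \emph{Bull. Soc. Math. France} 111 (1983).

\bibitem[BST12]{BST12} I.~Benjamini, O.~Schramm, and \'A.~Tim\'ar. On the separation profile of infinite graphs. \emph{Groups Geom. Dyn.} 6 (2012).

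\bibitem[Ben22]{Ben22} O.~Bensaid. Coarse embeddings of symmetric spaces and Euclidean buildings. arXiv:2201.06442.

\bibitem[BGT24]{BGT24} O.~Bensaid, A.~Genevois, and R.~Tessera. Coarse separation and large-scale geometry of wreath products. arXiv:2401.18025.

\bibitem[BGT26]{BGT26} O.~Bensaid, A.~Genevois, and R.~Tessera. Coarse separation and splittings in right-angled Artin groups. arXiv:2603.24706.

\bibitem[Bre93]{Bre93} G.~Bredon. \emph{Topology and geometry}. Springer, 1993.

\bibitem[BH99]{BH99} M.~Bridson and A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem[BS02]{BS02} S.~Buyalo and V.~Schroeder. Hyperbolic rank and subexponential corank of metric spaces. \emph{Geom. Funct. Anal.} 12 (2002).

\bibitem[Ebe96]{Ebe96} P.~Eberlein. \emph{Geometry of nonpositively curved manifolds}. University of Chicago Press, 1996.

\bibitem[Gro10]{Gro10} M.~Gromov. Singularities, expanders and topology of maps. Part 2. \emph{Geom. Funct. Anal.} 20 (2010).

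\bibitem[HMT23]{HMT23} D.~Hume, J.~Mackay, and R.~Tessera. Asymptotic dimension for covers with controlled growth. arXiv:2303.01969.

\bibitem[KK05]{KK05} M.~Kapovich and B.~Kleiner. Coarse Alexander duality and duality groups. \emph{J. Differential Geom.} 69 (2005).

\bibitem[KP20]{KP20} R.~Kropholler and M.~Pengitore. A coarse embedding theorem for homological filling functions. arXiv:2008.11090.

\bibitem[LY21]{LY21} E.~Leuzinger and R.~Young. Filling functions of arithmetic groups. \emph{Ann. of Math.} 193 (2021).

\bibitem[MS74]{MS74} J.~Milnor and J.~Stasheff. \emph{Characteristic classes}. Princeton University Press, 1974.

\end{thebibliography}

\end{document}
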